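\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\re}{Re}

\title[A stable bulk gap from entanglement]{A stable bulk gap from the entanglement of the ground state}
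\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a condition on the local density matrices of a quantum spin state implies a stable bulk gap, in every dimension. The condition asks that staircase-shaped regions can be enlarged by local quantum channels, with errors that decay faster than any power. Every such state is the gapped ground state of a rapidly decaying frustration-free interaction, and the gap persists under all weak, rapidly decaying perturbations. No Hamiltonian, gap or translation invariance is assumed. The condition follows from approximate entanglement bootstrap axioms, is constant on gapped phases, and holds for all invertible states, including chiral ones.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The stability theory of topologically ordered phases starts from a Hamiltonian that is already known to be gapped. Bravyi, Hastings and Michalakis treated commuting models \cite{BHM,BH}, and Michalakis and Zwolak treated frustration-free models with local topological quantum order (LTQO) and a local gap \cite{MZ}. Nachtergaele, Sims and Young allowed the finite-volume gaps to close polynomially, as they may in the presence of edge modes, and required a uniform gap only in the bulk \cite{NSY}. The bulk gap is usually the hardest hypothesis to verify. The martingale method \cite{N96} and the finite-size criteria \cite{Knabe,GM,LM,Anshu} rely on good finite-volume gaps, which edge modes can destroy.

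A phase is expected to be a property of its ground state. One would therefore like to recognize a stable gap from the state alone. The entanglement bootstrap of Shi, Kato and Kim \cite{SKK} proposes entropy identities for this purpose. When they hold exactly in two dimensions, there is a commuting parent Hamiltonian with a stable gap, by a theorem of Kim, Lin, Ranard and Shi \cite{KLRS}; see \cite{KO} for infinite systems. Exact identities are fragile, however. They are not preserved by finite-depth circuits, and for finite-dimensional spins they are incompatible with chirality, as measured by the modular commutator \cite{LLMS}. Kim, Kitaev and Ranard removed the first difficulty with the notion of an \emph{extendible} state, which they propose as a definition of topological order in any dimension \cite{KKR}. They work with zero error and leave the approximate setting open. Once errors are allowed, the local support projections need not commute and may be trivial, so the argument of \cite{KLRS} is not available.

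In this work we prove that approximate extendibility implies a stable bulk gap. We construct a frustration-free parent Hamiltonian, show that it is gapped (Theorem~\ref{thm:gap}), and show that the gap is stable (Theorem~\ref{thm:stable}). The hypothesis is modelled on \cite{KKR}, but it is imposed only for staircase-shaped regions and it tolerates rapidly decaying errors. It is implied by an inequality between entropies of unions of neighboring blocks, and it is invariant under quasi-local automorphisms (Proposition~\ref{prop:class}). For such states the bulk gap assumed in \cite{NSY} becomes a conclusion (Corollary~\ref{cor:main}). Gapped parent Hamiltonians were known for invertible states \cite{KSY}, and a gap was derived from locality of boundary states for two-dimensional PEPS in \cite{KLP}. The opposite direction, from a gap to an area law, has been established in one and two dimensions \cite{Hastings07,OpenAI}.

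The proof compares two rates. An extendible state can be grown on a cube of side $L$ in $O(L)$ parallel rounds of local operations, each of which acts almost trivially where there are no excitations. It follows that a test of the state at scale $L$ is at most about $L$ times as sensitive as the tests at a fixed scale. An inequality of Knabe type \cite{Knabe,GM} shows that a gapless frustration-free system would need a factor $L^2$. Two further steps make this comparison rigorous. We replace approximate local projections by exact quasi-local annihilators, and we convert every absolute error into a relative one. The resulting form bound plays the role of the Michalakis--Zwolak bound, and stability then follows by the spectral flow strategy of \cite{BH,MZ,NSY}.

Our condition is sufficient, and we do not claim that it is necessary. In particular, extendibility is designed to fail at domain walls between distinct phases \cite{KKR}. We also do not decide whether LTQO and polynomial local gaps alone imply a bulk gap.

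\section{Setup and statement of the main results}\label{sec:main}

\subsection{Setup and notation}\label{sec:setup}

We give $\bZ^d$, $d\ge1$, the $\ell^\infty$ norm and write $b_x(r)$ for the closed ball of radius $r$ about $x$. For $X\subset\bZ^d$, set
\[
X^{+m}=\bigcup_{x\in X}b_x(m),\qquad X^{-m}=\{x: b_x(m)\subset X\}.
\]
Each site carries a finite-dimensional Hilbert space. We denote by $\cA_X$ the observables in $X$, by $\cA^\loc$ the local observables, and by $\cA$ their norm closure. Let $\Pi_{x,r}$ be the tracial conditional expectation onto $\cA_{b_x(r)}$, and put
\[
\|A\|_{x,n}=\|A\|+\sup_{r\ge0}\,(1+r)^n\|A-\Pi_{x,r}(A)\|.
\]
A family $(A_x)_{x\in\bZ^d}$ in $\cA$ is \emph{almost local} if $\sup_x\|A_x\|_{x,n}<\infty$ for every $n$. An \emph{interaction} is an almost local family $\Phi$ of self-adjoint elements. It defines the derivation $\delta(A)=\sum_x[\Phi_x,A]$. Two states are \emph{in the same phase} if $\omega'=\omega\circ\alpha$, where $\alpha$ is generated in finite time by a norm-continuous time-dependent interaction whose norms are bounded uniformly in time.

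A \emph{decay function} is a non-increasing function $\eps:[0,\infty)\to(0,\infty)$ that is $O(r^{-n})$ for every $n$. The symbol $\eps$ stands for such a function and $C$ for a constant. Both may change from line to line, and neither depends on lattice positions, scales or vectors.

Let $\omega$ be a state with GNS triple $(\cH,\pi,\Omega)$. Since $\pi$ is faithful, we omit it. Vectors in $\cA^\loc\Omega$ are called \emph{local}. If $\omega$ is a ground state of $\Phi$, its GNS Hamiltonian $H\ge0$ satisfies $HA\Omega=\delta(A)\Omega$, and the local vectors form a core (see Lemma~\ref{lem:LR}). The inequality
\begin{equation}\label{gapineq}
\omega(A^*\delta(A))\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big)\quad\text{for all }A\in\cA^\loc
\end{equation}
says that $\ker H=\bC\Omega$ and $\spec H\cap(0,\gamma)=\emptyset$. In this case we say that $\omega$ has \emph{bulk gap} at least $\gamma$.

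For finite $Z$ we factorize $\cH=\cH_Z\otimes\cH_E$. For $S\subset Z$, let $\rho_{SE}$ be the density matrix of $\Omega$ on $\cH_S\otimes\cH_E$. Any other purification of $\omega|_{\cA_Z}$ can be used in place of $\Omega$ below, so our conditions involve only local density matrices.

A \emph{staircase} with corner $o$ is a finite, possibly empty, set $X\subset o+\bN_0^d$ such that $x\in X$ and $o\le y\le x$ imply $y\in X$. Here the order is coordinatewise. With $\one=(1,\dots,1)$, we have
\begin{equation}\label{erosion}
X^{-m}=\{x: x\ge o+m\one,\ x+m\one\in X\},
\end{equation}
which is a staircase with corner $o+m\one$.

\subsection{Main results}

We say that $\omega$ has \emph{$(\ell,m,\eta)$-extensions} if the following holds. Let $B$ be a cube of side at most $\ell$, and let $X\subset X'$ be staircases with a common corner and $X'\setminus X\subset B$. Put
\begin{equation}\label{regions}
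Z=B^{+m},\qquad S=X\cap Z,\qquad S'=(X')^{-m}\cap Z.
\end{equation}
Then there is a quantum channel $\cR$ from the spins in $S$ to the spins in $S'$ such that
\begin{equation}\label{ext}
\|(\cR\otimes\mathrm{id}_E)(\rho_{SE})-\rho_{S'E}\|_1\le\eta .
\end{equation}
Thus the channel adds a step to the staircase, and it may lose a boundary layer of width $m$ in doing so.

\begin{assumption}[Extendibility]\label{ass:ext}
For every $M\in\bN$ there is a decay function $\eps_M$ such that $\omega$ has $(Mm,m,\eps_M(m))$-extensions for all $m\in\bN$.
\end{assumption}

We call such states \emph{extendible}. The next proposition describes how they arise. We write $\mathsf S$ for the von Neumann entropy in $\omega$, and $\mathsf S(X|Y)=\mathsf S(X\cup Y)-\mathsf S(Y)$.

\begin{prop}\label{prop:class}
\begin{enumerate}
\item[(i)] Suppose that there is a decay function $\eps$ with the following property for all large $u$. Whenever $D$ and $D\cup\beta$ are staircases with a common corner, built from a grid of cubic blocks of side $u$, and $\beta$ is a single block outside $D$, one has
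\begin{equation}\label{entropic}
\mathsf S(\beta\,|\,N\cap D)+\mathsf S\big(\beta\,|\,N\setminus(D\cup\beta)\big)\le\eps(u),\qquad N=\beta^{+u}.
\end{equation}
Then $\omega$ is extendible.
\item[(ii)] Every state in the same phase as an extendible state is extendible.
\item[(iii)] A stacked state $\omega\otimes\omega'$ is extendible if and only if $\omega$ and $\omega'$ are.
\end{enumerate}
\end{prop}

For $d=2$, the left side of \eqref{entropic} is the quantity in axiom A0 of \cite{SKK} if $D=\emptyset$, and the quantity in axiom A1 otherwise. It vanishes for quantum double and string-net ground states. By (ii) and (iii), every tensor factor of a state in one of these phases is extendible. So is every invertible state, in any dimension. Slices of staircases are staircases, so parallel layers of two-dimensional states that satisfy \eqref{entropic} with zero error form an extendible state on $\bZ^3$. Excitations of restricted mobility are therefore allowed.

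\begin{thm}[Existence of the bulk gap]\label{thm:gap}
Let $\omega$ satisfy Assumption~\ref{ass:ext}. There is an almost local family $(a_x)$ with $a_x\Omega=0$ such that $\omega$ has a positive bulk gap $\gamma_0$ for the frustration-free interaction $h_x=a_x^*a_x$. Moreover, its GNS Hamiltonian $H_0$ satisfies
\begin{equation}\label{formbound}
\sum_x|\ip{\psi}{Y_x\psi}|\le C\sup_x\|Y_x\|_{x,d+2}\,\ip{\psi}{H_0\psi}
\end{equation}
for all local $\psi$ and all families of self-adjoint $Y_x\in\cA$ with $Y_x\Omega=0$. If $\omega$ is translation invariant, $h$ can be chosen translation invariant.
\end{thm}

\begin{thm}[Stability of the bulk gap]\label{thm:stable}
Let $\omega$ satisfy Assumption~\ref{ass:ext} and be a ground state of an interaction $\Phi$ whose GNS Hamiltonian satisfies $H\ge cH_0$ on local vectors, for some $c>0$. Let $\gamma\ge c\gamma_0$ be the gap of $H$, let $0<\gamma'<\gamma$, and let $\Psi$ be any interaction. There is $s_0>0$, depending on $\Psi$ only through upper bounds on the norms $\sup_x\|\Psi_x\|_{x,n}$, such that for $|s|\le s_0$:
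\begin{enumerate}
\item[(i)] For every finite $\Lambda$, the operator $H+s\sum_{x\in\Lambda}\Psi_x$ has a simple lowest eigenvalue and a gap of at least $\gamma'$ above it.
\item[(ii)] As $\Lambda\uparrow\bZ^d$, the ground states in (i) converge to a ground state $\omega_s$ of $\Phi+s\Psi$ with bulk gap at least $\gamma'$. The state $\omega_s$ is in the same phase as $\omega$, and hence extendible.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:stable} applies to $\Phi=h$. It also applies to $\Phi=\Phi'+th$ for every $t>0$ and every interaction $\Phi'$ that has $\omega$ as a ground state, whether $\Phi'$ is frustrated or not.

For the last statement we recall the hypotheses of \cite{NSY}, taking balls as the local volumes. Let $h'$ be a bounded, finite-range interaction with $h'_x\ge0$ and $\omega(h'_x)=0$. Let $H'_{x,n}$ be the sum of its terms supported in $b_x(n)$, and let $G_{x,n}$ project onto $\ker H'_{x,n}$. \emph{Polynomial local gaps} and \emph{LTQO} mean that, for some $\gamma_1>0$ and $p\ge0$ and all $n\ge1$,
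\begin{gather}
H'_{x,n}\ge\gamma_1n^{-p}(1-G_{x,n}),\label{localgap}\\
\|G_{x,n}AG_{x,n}-\omega(A)G_{x,n}\|\le\eps(n)\|A\|\quad\text{for all }A\in\cA_{b_x(n/2)}.\label{LTQO}
\end{gather}

\begin{cor}\label{cor:main}
Let $\omega$ satisfy Assumption~\ref{ass:ext}.
\begin{enumerate}
\item[(i)] The phase of $\omega$ contains a gapped ground state of a finite-range interaction.
\item[(ii)] If $h'$ satisfies \eqref{localgap} and \eqref{LTQO}, then $\omega$ has a positive bulk gap for $h'$, and Theorem~\ref{thm:stable} applies with $\Phi=h'$.
\end{enumerate}
\end{cor}

\section{Quasi-locality, local moves and local tests}\label{sec:ql}

\subsection{Quasi-locality}

We need a Lieb--Robinson bound with a polynomial light cone. Bounds of this kind are known (see, e.g., \cite{EMNY}), and the following version has a short proof. Existence of the dynamics is proved in \cite{NSY1}.

\begin{lemma}\label{lem:LR}
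Let $\tau_t$ be the evolution over a time $t$ generated by a possibly time-dependent interaction with uniformly bounded norms. If $A\in\cA_X$ and $r\ge\max(1,t^4)$, then $\tau_t(A)$ is within $|X|^2\eps(r)\|A\|$ of $\cA_{X^{+r}}$. Consequently,
\begin{equation}\label{LRnorm}
\|\tau_t(A)\|_{x,n}\le C_n(1+|t|)^{4n}\|A\|_{x,n}.
\end{equation}
The constants depend only on the norms of the interaction.
\end{lemma}

\begin{proof}
Let $L=\lceil\sqrt r\rceil$, and let $\tau^L$ be generated by the terms $\Pi_{y,L}(\Phi_y)$. Expand these terms telescopically over balls. The usual Lieb--Robinson iteration \cite{LR,NSY1} gives
\[
\|[\tau^L_t(A),A']\|\le2|X|\,\|A\|\|A'\|\,e^{C|t|-\varrho/(2L)}
\]
when $A'$ is supported at distance at least $\varrho$ from $X$, with $C$ independent of $L$. Hence $\tau_t^L(A)$ is within $|X|\eps(\varrho)\|A\|$ of $\cA_{X^{+\varrho}}$ for all $\varrho\ge r$.

By Duhamel's formula, $\|\tau_t(A)-\tau^L_t(A)\|$ is at most the time integral of
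\[
\sum_y\|[\Phi_y-\Pi_{y,L}(\Phi_y),\tau^L_{t'}(A)]\|.
\]
Each $y\in X^{+3r}$ contributes at most $\eps(L)\|A\|$. Each $y$ at distance $\varrho>3r$ from $X$ contributes at most $|X|\eps(\varrho)\|A\|$, as one sees by localizing both entries within distance $\varrho/3$. This proves the first claim. For \eqref{LRnorm}, apply it to $\Pi_{x,r/2}(A)$ when $r\ge2+2t^4$, and use the trivial bound otherwise.
\end{proof}

In particular, the observables with all norms $\|\cdot\|_{0,n}$ finite are invariant under the dynamics. Applied to $\Omega$, they give a core for the GNS Hamiltonian. Such an observable $A$ satisfies $\delta(\Pi_{0,r}(A))\to\delta(A)$, so the local vectors form a core as well.

\subsection{Moves and tests}\label{sec:moves}

For finite $X$, define the set of vectors that are \emph{intact on $X$} by
\[
\cD_X=\{O\Omega: O\in\mathcal B(\cH),\ \|O\|\le1,\ O\text{ commutes with }\cA_X\}.
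\]
Thus $\cD_\emptyset$ is the unit ball of $\cH$, and $\cD_X$ decreases as $X$ grows. An extension channel gives an operator that enlarges the intact region and almost fixes $\Omega$.

\begin{lemma}[Moves]\label{lem:move}
Suppose that \eqref{ext} holds. There is a contraction $F\in\cA_Z$ with $\|F\Omega-\Omega\|\le\sqrt\eta$ and the following property. For every finite $J$ disjoint from $Z$, it maps $\cD_{S\cup J}$ into the $\sqrt\eta$-neighborhood of $\cD_{S'\cup J}$.
\end{lemma}

\begin{proof}
Let $V:\cH_S\to\cH_{S'}\otimes\cG$ be a Stinespring isometry for $\cR$. The vectors $V\Omega$ and $\Omega$ purify the two states in \eqref{ext}. By Uhlmann's theorem and the Fuchs--van de Graaf inequality, there is a contraction $W:\cG\otimes\cH_{Z\setminus S}\to\cH_{Z\setminus S'}$ with $\ip{\Omega}{WV\Omega}\ge1-\eta/2$. Put $F=WV\in\cA_Z$. Then
\begin{equation}\label{VW}
\|F\Omega-\Omega\|^2\le\eta,\qquad\|V\Omega-W^*\Omega\|^2\le\eta .
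\end{equation}
A contraction $O$ that commutes with $\cA_{S\cup J}$ acts on $\cH_{Z\setminus S}\otimes\cH_E$. Hence $FO\Omega=WOV\Omega$, which is within $\sqrt\eta$ of $WOW^*\Omega$. The contraction $WOW^*$ acts on $\cH_{Z\setminus S'}\otimes\cH_E$ and commutes with $\cA_J$.
\end{proof}

From here on we assume that $\omega$ is extendible, except in Section~\ref{sec:class}. We use the scales $r_k=2^k$, $k\ge1$. The case $X=\emptyset$ of the assumption provides a substitute for the LTQO projections.

\begin{lemma}[Tests]\label{lem:test}
There are orthogonal projections $P_{x,k}=1-Q_{x,k}\in\cA_{b_x(2r_k)}$ such that $\|Q_{x,k}\Omega\|\le\eps(r_k)$ and, for all $A\in\cA_{b_x(r_k)}$,
\begin{gather}
\|P_{x,k}AP_{x,k}-\omega(A)P_{x,k}\|\le\eps(r_k)\|A\|,\label{test1}\\
\|AP_{x,k}\|\le\|A\Omega\|+\eps(r_k)\|A\|.\label{test2}
\end{gather}
\end{lemma}

\begin{proof}
Take $m=r_k/2$, $X=\emptyset$ and $X'=B=b_x(3m)$. Then $Z=b_x(2r_k)$ and $S'=b_x(r_k)$, and \eqref{ext} holds with $\eta=\eps_7(m)$. Let $V$, $W$ and $F$ be as in the preceding proof. The channel prepares a fixed state $\sigma$. Thus $V^*AV=\sigma(A)1$ and $|\sigma(A)-\omega(A)|\le\eta\|A\|$ for $A\in\cA_{S'}$.

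Let $P$ be the spectral projection of $(V-W^*)^*(V-W^*)\in\cA_Z$ for the interval $[0,\sqrt\eta]$. By \eqref{VW} and Markov's inequality,
\[
\omega(1-P)\le\sqrt\eta,\qquad\|(V-W^*)P\|\le\eta^{1/4}.
\]
It follows that $\|F^*P-P\|\le\eta^{1/4}$. Since $F$ is a contraction, this gives $\|FP-P\|^2\le2\eta^{1/4}$. The operator $W$ commutes with $A$. Therefore, up to errors $\eps(r_k)\|A\|$,
\[
\omega(A)P\approx PV^*AVP\approx PWAVP=PAFP\approx PAP .
\]
This is \eqref{test1}. Applying it to $A^*A$ gives \eqref{test2}.
\end{proof}

If $\omega$ is translation invariant, we choose the projections covariantly.

\subsection{Proof of Proposition~\ref{prop:class}}\label{sec:class}

Small values of $m$ are irrelevant, because \eqref{ext} always holds with $\eta=2$.

\emph{(i)} Given the data in \eqref{regions}, take the grid of blocks of side $u=\lfloor m/2\rfloor$ based at the common corner. Let $D_0$ and $D_1$ be the unions of the blocks contained in $X$ and in $X'$. Both are staircases, and $D_1\supset(X')^{-m}$. Pass from $D_0$ to $D_1$ by adding one block $\beta$ at a time, keeping a staircase $D$ at each step. The number of steps is bounded in terms of $M$ and $d$. Each added block meets $B$, so $N=\beta^{+u}\subset Z$.

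Let $E_N$ purify the state on $N$. The left side of \eqref{entropic} equals the conditional mutual information $I(\beta:E_N\,|\,N\cap D)$. By the Fawzi--Renner theorem \cite{FR}, a channel on $N\cap D$ creates $\beta$ with trace-norm error at most $2\sqrt{\eps(u)}$, including all correlations with $E_N$. Compose these channels and discard the sites outside $S'$.

\emph{(ii)} We first treat a single layer $U$, that is, a product of unitary gates with disjoint supports of diameter at most $u$. We claim that if $\Omega$ has $(\ell,m,\eta)$-extensions and $m\ge3u$, then $U\Omega$ has $(\ell,m+2u,\eta)$-extensions.

Given $B$, $X$ and $X'$, define $Z$ and $S'$ by \eqref{regions} with margin $m+2u$. By \eqref{erosion}, the staircases $X^{-u}$ and $(X')^{-u}$ differ only in $B-u\one$. Put $Z_0=(B-u\one)^{+m}$. We obtain a channel $\cR$ for $\Omega$ from $S_0=X^{-u}\cap Z_0$ to $S_0'=(X')^{-(m+u)}\cap Z_0$. The new channel consists of four steps:
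\begin{enumerate}
\item undo the gates that meet $S_0$, all of which lie in $X\cap Z$;
\item apply $\cR$;
\item apply the gates that meet both $Z_0$ and $S'$;
\item discard the sites outside $S'$.
\end{enumerate}

Gates disjoint from $Z_0$ act on the purifying system of $Z_0$, so we may absorb them into $\Omega$. The other gates lie in $Z$. Let $J$ be the set of sites outside $Z_0$ that are not in the support of a gate still present after step (1). Then $J\supset Z^c$. After step (2), the state on $S_0'\cup J$, together with any purifying system, is $\eta$-close to that of $\Omega$.

A gate used in step (3) lies in $(X')^{-(m+u)}$, so its sites in $Z_0$ belong to $S_0'$. If it also has a site outside $Z_0$, its distance from $B$ exceeds $m-2u\ge u$. It then lies in $X^{-u}$ and was undone in step (1). Hence all gates in step (3), and all sites of $S'$, lie in $S_0'\cup(J\cap X)$. The gates not restored miss $S'\cup Z^c$. This proves the claim.

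Now let $\alpha$ be generated by an interaction, and fix $M$, $m$ and $B$. By Lemma~\ref{lem:LR} and Duhamel's formula, $\alpha$ agrees on $\cA_{B^{+m}}$, up to $\eps(m)$, with the unitary evolution generated inside $B^{+2m}$. We use the block decomposition of Haah, Hastings, Kothari and Low \cite{HHKL}, whose only input is a Lieb--Robinson bound. It approximates this unitary, up to $\eps(m)$, by $n=3^d$ layers of gates of diameter at most $u=\lfloor m/(2n+3)\rfloor$. Apply the claim $n$ times, starting from the margin $m-2nu\ge3u$. Finally, by Uhlmann's theorem, changing the density matrix on $Z$ by $\eta'$ in trace norm changes the error in \eqref{ext} by at most $C\sqrt{\eta'}$.

\emph{(iii)} Errors add under tensor products of channels. Conversely, given a channel for $\omega\otimes\omega'$, adjoin an independent copy of $\omega'|_{\cA_S}$, apply the channel, and discard the second factor. \qed

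\section{Construction of a frustration-free parent Hamiltonian}\label{sec:parent}

\subsection{Growing a cube in linear time}

The next estimate bounds a large test by small ones. What matters is that the prefactor inside the square root is linear in the ratio $K$ of the scales.

\begin{prop}\label{prop:grow}
There is a constant $C_0$, depending only on $d$, with the following property. Fix $K=2^\kappa$ with $\kappa\ge1$. For all large $k$ there is a list $I$ of at most $C_0K^d$ points of $b_0(C_0Kr_k)$ such that, for all $x\in\bZ^d$ and $\psi\in\cH$,
\begin{equation}\label{grow}
\|Q_{x,k+\kappa}\psi\|\le\Big(C_0K\sum_{y\in I}\|Q_{x+y,k}\psi\|^2\Big)^{1/2}+\eps(r_k)\|\psi\|.
\end{equation}
The decay function may depend on $K$.
\end{prop}

\begin{proof}
Fix a power of two $M\ge4d\,9^d$. Set $\ell=r_k/2$, $m=\ell/M$ and $T=20dK$, with $k$ large enough that $m$ is an integer. Consider the blocks $\ell n+\{0,\dots,\ell-1\}^d$, where $n\in\bN_0^d$ and $\sum_in_i<T$. Sort them into $N=9^dT$ rounds, first by the value of $\sum_in_i$ and then by the class of $n$ modulo $9$. The union $D_j$ of the blocks in the first $j$ rounds is a staircase with corner $0$. Put $X_j=D_j^{-jm}$, so that $X_0=\emptyset$.

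Let $\beta$ be a block in round $j+1$. Then $D_j\cup\beta$ is a staircase. By \eqref{erosion}, the staircase $X_\beta=(D_j\cup\beta)^{-jm}$ differs from $X_j$ only in the cube $B_\beta=\beta-jm\one$. Let $F_\beta$ be the move of Lemma~\ref{lem:move} for $X_j\subset X_\beta$, supported in $Z_\beta=B_\beta^{+m}$. If $y_\beta$ is the corner of $B_\beta$, then $Z_\beta\subset b_{y_\beta}(r_k)$. Within one round, the points $y_\beta$ are at distance at least $9\ell$ from each other. The balls $b_{y_\beta}(2r_k)$ are therefore disjoint. Write $\mathbf F_{j+1}$ for the product of the moves in round $j+1$.

We first follow the intact region. Up to an error $\eps(r_k)$, Lemma~\ref{lem:move} shows that $\mathbf F_{j+1}$ maps $\cD_{X_j}$ into the vectors that are intact on
\begin{equation}\label{intact}
\Big(X_j\setminus\bigcup_\beta Z_\beta\Big)\cup\bigcup_\beta\big(X_\beta^{-m}\cap Z_\beta\big).
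\end{equation}
This set contains $X_{j+1}$. Indeed, if $z\in X_{j+1}$, then $b_z(m)\subset D_{j+1}^{-jm}=X_j\cup\bigcup_\beta X_\beta$, and $b_z(m)$ meets $B_\beta$ only if $z\in Z_\beta$. So $z$ belongs to $X_\beta^{-m}$ if it lies in $Z_\beta$, and to $X_j$ if it lies in none of these sets.

Consequently $\mathbf F=\mathbf F_N\cdots\mathbf F_1$ maps the unit ball into the $\eps(r_k)$-neighborhood of $\cD_{X_N}$. Now $D_N$ contains $\{0,\dots,20K\ell-1\}^d$, and $Nm\le5K\ell$. Thus $X_N$ contains the support $b_{x_0}(4K\ell)$ of $Q_{x_0,k+\kappa}$, where $x_0=10K\ell\one$. Since $\|Q_{x_0,k+\kappa}\Omega\|\le\eps(r_k)$, we obtain
\begin{equation}\label{QF}
\|Q_{x_0,k+\kappa}\mathbf F\psi\|\le\eps(r_k)\|\psi\|.
\end{equation}

Next we bound how much $\mathbf F$ changes $\psi$. By \eqref{test2}, $\|(F_\beta-1)P_{y_\beta,k}\|\le\eps(r_k)$. Let $\mathbf P_j$ be the product of the commuting projections $P_{y_\beta,k}$ in round $j$. Then $\|(\mathbf F_j-1)\mathbf P_j\|\le\eps(r_k)$, while $1-\mathbf P_j\le\sum_\beta Q_{y_\beta,k}$. Hence
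\[
\|(\mathbf F_j-1)\psi\|\le2\Big(\sum_{\beta\text{ in round }j}\|Q_{y_\beta,k}\psi\|^2\Big)^{1/2}+\eps(r_k)\|\psi\|.
\]
The $\mathbf F_j$ are contractions, so $\|\mathbf F\psi-\psi\|\le\sum_j\|(\mathbf F_j-1)\psi\|$. The Cauchy--Schwarz inequality over the $N$ rounds gives
\[
\|\mathbf F\psi-\psi\|\le\Big(4N\sum_\beta\|Q_{y_\beta,k}\psi\|^2\Big)^{1/2}+\eps(r_k)\|\psi\|.
\]
Together with \eqref{QF}, this proves \eqref{grow} at $x_0$, with $I$ the list of the at most $T^d$ points $y_\beta-x_0$. For any other $x$, translate the blocks. This leaves $I$ unchanged.
\end{proof}

\subsection{Exact annihilators}

The error in \eqref{grow} is proportional to $\|\psi\|$ and cannot be summed over $x$. To remove it, we replace the tests by operators that annihilate $\Omega$ exactly.

\begin{lemma}\label{lem:ann}
The limits $a_{x,k}=\lim_{n\to\infty}Q_{x,k}Q_{x,k+1}\cdots Q_{x,n}$ exist in norm and have the following properties.
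\begin{enumerate}
\item[(i)] They are contractions with $a_{x,k}\Omega=0$ and $a_{x,k}=Q_{x,k}a_{x,k+1}$. Moreover,
\[
\|a_{x,k}-Q_{x,k}\|\le\eps(r_k),\qquad\|a_{x,k}-\Pi_{x,r}(a_{x,k})\|\le\eps(r)\quad\text{for }r\ge2r_k.
\]
\item[(ii)] If $Y\in\cA$ and $Y\Omega=0$, then
\begin{gather}
\|YP_{x,i}\|\le2\|Y-\Pi_{x,r_i}(Y)\|+\eps(r_i)\|Y\|,\label{YP}\\
Y(1-a_{x,k})=\sum_{i\ge k}YP_{x,i}\,a_{x,i+1}.\label{expand}
\end{gather}
\item[(iii)] If $|x-y|\le r_n/2$ and $4r_j\le r_n$, then for all $\psi\in\cH$,
\begin{equation}\label{relative}
\|a_{y,j}(1-a_{x,n})\psi\|\le\sum_{i>n}\eps(r_i)\|a_{x,i}\psi\|.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Q_{x,n}\in\cA_{b_x(r_{n+1})}$, inequality \eqref{test2} gives $\|Q_{x,n}P_{x,n+1}\|\le\eps(r_n)$. This bounds the difference of consecutive partial products. The limit therefore exists and is within $\eps(r_n)$ of the partial product ending at $n$, which is supported in $b_x(2r_n)$. It annihilates $\Omega$ because $Q_{x,n}\Omega\to0$. This proves (i).

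For \eqref{YP}, apply \eqref{test2} to $\Pi_{x,r_i}(Y)$. By (i), $a_{x,i+1}-a_{x,i}=P_{x,i}a_{x,i+1}$, so the series in \eqref{expand} telescopes. Its remainder $Y(1-a_{x,n})$ tends to zero, since its norm is at most $\|YP_{x,n}\|+\eps(r_n)\|Y\|$.

Under the hypotheses of (iii), and for $i\ge n$, we have $b_y(r_i/2)\subset b_x(r_i)$ and $r_i/2\ge2r_j$. Thus $\|a_{y,j}P_{x,i}\|\le\eps(r_i)$ by (i) and \eqref{YP}. Now use \eqref{expand}.
\end{proof}

For a local vector $\psi=A\Omega$, define
\[
\nu_k(\psi)=\Big(\sum_x\|a_{x,k}\psi\|^2\Big)^{1/2}.
\]
By Lemma~\ref{lem:ann}(i), $\nu_k$ is non-decreasing in $k$. Also $a_{x,k}\psi=[a_{x,k},A]\Omega$, which decays rapidly once $x$ is farther than $2r_k$ from the support of $A$. Hence
\begin{equation}\label{apriori}
\nu_k(\psi)\le C_A\,r_k^{d/2}.
\end{equation}

\subsection{A relative form bound}

We can now show that a single scale controls all the others.

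\begin{prop}\label{prop:scales}
There is $k_0$ such that $\nu_k(\psi)^2\le r_k^{d+3/2}\,\nu_{k_0}(\psi)^2$ for all $k$ and all local $\psi$.
\end{prop}

\begin{proof}
Fix $K=2^\kappa$ with $K^{1/4}\ge2C_0$. By Lemma~\ref{lem:ann}(i), inequality \eqref{grow} remains true with each $Q$ replaced by the corresponding $a$. Let $n=k+\kappa'$, where $\kappa'$ is fixed and $2^{\kappa'}\ge\max(2C_0,4)K$. Apply \eqref{grow} to the vector $a_{x,n}\psi$. Then use \eqref{relative} to replace $a_{x,n}\psi$ by $\psi$ on the left side and in the sum over $I$. The result is
\[
\|a_{x,k+\kappa}\psi\|\le\Big(C_0K\sum_{y\in I}\|a_{x+y,k}\psi\|^2\Big)^{1/2}+\sum_{i\ge n}\eps(r_i)\|a_{x,i}\psi\|.
\]
Taking $\ell^2$ norms in $x$, we find for all large $k$ that
\begin{equation}\label{recursion}
\nu_{k+\kappa}\le C_0K^{(d+1)/2}\nu_k+\sum_{i>k}\eps(r_i)\nu_i .
\end{equation}

Put $\lambda=2^{d/2+3/4}$ and $\Theta=\sup_k\lambda^{-k}\nu_k$. This is finite by \eqref{apriori}. Our choice of $K$ gives $C_0K^{(d+1)/2}\le\lambda^\kappa/2$. Choose $k_1$, independently of $\psi$, such that \eqref{recursion} holds for $k\ge k_1$ and $\sum_{i>k_1}\eps(r_i)\lambda^i\le1/4$. With $k_0=k_1+\kappa$, it follows that $\lambda^{-k}\nu_k\le3\Theta/4$ for all $k\ge k_0$. Therefore $\Theta=\max_{k<k_0}\lambda^{-k}\nu_k\le\nu_{k_0}$.
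\end{proof}

We define the parent interaction by
\[
a_x=a_{x,k_0},\qquad h_x=a_x^*a_x.
\]
It is almost local by Lemma~\ref{lem:ann}(i), and it is translation invariant if $\omega$ is. Since $h_x\ge0$ and $h_x\Omega=0$, the state $\omega$ is a frustration-free ground state. For local $\psi$, the series $H_0\psi=\sum_xh_x\psi$ converges absolutely, and $\ip{\psi}{H_0\psi}=\nu_{k_0}(\psi)^2$.

\begin{prop}\label{prop:form}
Suppose that $Y_x\Omega=0$ and $\|Y_x\|_{x,d+2}\le1$ for all $x$. For local $\psi$,
\begin{equation}\label{onesided}
\sum_x\|Y_x\psi\|^2\le C\ip{\psi}{H_0\psi}.
\end{equation}
If the $Y_x$ are self-adjoint, then \eqref{formbound} holds as well.
\end{prop}

\begin{proof}
Put $P_{x,0}=1$. By \eqref{YP} and \eqref{expand},
\[
Y_x=\sum_{i\ge1}Y_xP_{x,i-1}a_{x,i},\qquad\|Y_xP_{x,i-1}\|\le c_i:=Cr_i^{-d-2}.
\]
The left side of \eqref{onesided} is thus at most $(\sum_ic_i\nu_i)^2$. If $Y_x$ is self-adjoint, we expand on both sides and use $\|P_{x,j-1}Y_xP_{x,i-1}\|\le\min(c_i,c_j)\le\sqrt{c_ic_j}$. This gives
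\[
\sum_x|\ip{\psi}{Y_x\psi}|\le\Big(\sum_i\sqrt{c_i}\,\nu_i\Big)^2.
\]
Both series are at most $C\nu_{k_0}$ by Proposition~\ref{prop:scales}.
\end{proof}

\section{Proving the main results via the form bound}\label{sec:proofs}

\subsection{The bulk gap}

The argument below uses smoothly weighted local Hamiltonians, as in \cite{GM}. Proposition~\ref{prop:scales} takes the place of a finite-volume gap.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\psi$ be local and $\mathcal E=\ip{\psi}{H_0\psi}$. Take $k\ge k_0+2$, set $L=r_k/2$, and define
\[
\chi(y)=\max(0,1-|y|/L),\qquad H_x=\sum_y\chi(y-x)h_y.
\]
All constants below are independent of $L$.

We first bound $\sum_x\|H_x\psi\|^2$ from above. For $z=y+u$,
\[
\ip{h_y\psi}{h_z\psi}=\ip{a_y\psi}{h_za_y\psi}+\ip{a_y\psi}{[a_y,h_z]\psi}.
\]
The first term is non-negative. The commutator annihilates $\Omega$, and its norm is at most $\eps(|u|)$. For $r\ge2|u|$ it is within $\eps(r)$ of $\cA_{b_y(r)}$. Hence $\|[a_y,h_z]\|_{y,d+2}\le\eps(|u|)$. By \eqref{onesided} and the Cauchy--Schwarz inequality,
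\begin{equation}\label{pairs}
\sum_y\re\ip{h_y\psi}{h_{y+u}\psi}\ge-\eps(|u|)\,\mathcal E.
\end{equation}
Let $g(u)=\sum_y\chi(y)\chi(y+u)$. Then $g(0)\le CL^d$ and
\[
0\le g(0)-g(u)=\tfrac12\sum_y\big(\chi(y+u)-\chi(y)\big)^2\le CL^{d-2}|u|^2.
\]
Since $\sum_y\|h_y\psi\|<\infty$, we may expand the squares and use \eqref{pairs}:
\begin{equation}\label{knabe}
\begin{split}
\sum_x\|H_x\psi\|^2&=g(0)\|H_0\psi\|^2-\sum_u\big(g(0)-g(u)\big)\sum_y\re\ip{h_y\psi}{h_{y+u}\psi}\\
&\le CL^d\|H_0\psi\|^2+CL^{d-2}\mathcal E.
\end{split}
\end{equation}

On the other hand, $\sum_x\ip{\psi}{H_x\psi}=\mathcal E\sum_y\chi(y)\ge L^d\mathcal E/C$. In the first entry, write $\psi=a_{x,k}\psi+(1-a_{x,k})\psi$. By \eqref{relative} and Proposition~\ref{prop:scales}, the second part contributes at most
\[
\sum_x\sum_{y\in b_x(L)}\|a_y(1-a_{x,k})\psi\|\,\|a_y\psi\|\le CL^d\sqrt{\mathcal E}\sum_{i>k}\eps(r_i)\nu_i\le\eps(L)\mathcal E.
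\]
The first part contributes at most $\nu_k(\sum_x\|H_x\psi\|^2)^{1/2}$. For large $L$, Proposition~\ref{prop:scales} and \eqref{knabe} now give
\[
L^{2d}\mathcal E^2\le CL^{d+3/2}\mathcal E\big(L^d\|H_0\psi\|^2+L^{d-2}\mathcal E\big).
\]
Equivalently,
\[
\mathcal E\le CL^{3/2}\|H_0\psi\|^2+CL^{-1/2}\mathcal E.
\]
Fix $L$ so large that the last term is at most $\mathcal E/2$. We obtain $\|H_0\psi\|^2\ge\gamma_0\ip{\psi}{H_0\psi}$ on a core, for some $\gamma_0>0$. Thus $\spec H_0\cap(0,\gamma_0)=\emptyset$.

It remains to identify the kernel. If $H_0\psi=0$, approximate $\psi$ by local vectors in the graph norm. Proposition~\ref{prop:scales} shows that $a_{0,k}\psi=0$ for every $k$, so $P_{0,k}\psi\to\psi$. For local $A$, \eqref{test1} then gives
\[
\ip{\Omega}{A\psi}=\lim_k\ip{\Omega}{P_{0,k}AP_{0,k}\psi}=\omega(A)\ip{\Omega}{\psi}.
\]
Since $\Omega$ is cyclic, $\psi\in\bC\Omega$. The bound \eqref{formbound} was proved in Proposition~\ref{prop:form}.
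\end{proof}

\subsection{Proofs of Theorem~\ref{thm:stable} and Corollary~\ref{cor:main}}

We use the spectral flow \cite{HW,BMNS} to turn the perturbation into a sum of terms that annihilate $\Omega$, following \cite{BH,MZ,NSY}.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
It suffices to consider $0\le s\le1$. Fix an even real Schwartz function $w$ with integral one, whose Fourier transform is supported in $(-\gamma'/2,\gamma'/2)$. Put $\tilde w(t)=\int_t^\infty w$ for $t>0$ and $\tilde w(t)=-\int_{-\infty}^tw$ for $t<0$. Let $\Psi_\Lambda=\sum_{x\in\Lambda}\Psi_x$, let $H(s)=H+s\Psi_\Lambda$, and let $\tau^s_t$ be the dynamics implemented by $H(s)$. Define
\[
\cF_s(A)=\int w(t)\tau^s_t(A)\,dt,\qquad D_x(s)=\int\tilde w(t)\tau^s_t(\Psi_x)\,dt,\qquad D(s)=\sum_{x\in\Lambda}D_x(s).
\]
Let $U(s)\in\cA$ solve $U'=iDU$ with $U(0)=1$, and put $\alpha^\Lambda_s(A)=U(s)^*AU(s)$. By \eqref{LRnorm}, the families $D_x(s)$ and $\cF_s(\Psi_x)$ are almost local, uniformly in $\Lambda$ and $s$. Apply \eqref{LRnorm} once more, to the flow generated by the $D_x(s)$. This gives
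\begin{equation}\label{uniform}
\|\alpha^\Lambda_s(\cF_s(\Psi_x))\|_{x,d+2}\le C,
\end{equation}
with $C$ independent of $x$, $s$ and $\Lambda$.

The distributional derivative of $\tilde w$ is the unit mass at zero minus $w$. Hence $D(s)$ preserves the domain of $H$, and $i[H(s),D(s)]=\cF_s(\Psi_\Lambda)-\Psi_\Lambda$. It follows that $R(s)=U(s)^*(H(s)-i)^{-1}U(s)$ solves
\[
R'=-R\,\alpha_s^\Lambda(\cF_s(\Psi_\Lambda))\,R.
\]
By uniqueness for this equation,
\begin{equation}\label{conj}
\tilde H(s):=U(s)^*H(s)U(s)=H+\sum_{x\in\Lambda}\int_0^s\alpha^\Lambda_u(\cF_u(\Psi_x))\,du.
\end{equation}

Suppose that, on an interval $[0,s_1]$, the lowest eigenvalue of $H(s)$ is simple and has a gap of at least $\gamma'/2$ above it. By the choice of $w$, each $\cF_s(\Psi_x)$ commutes with the ground state projection of $H(s)$. So $\tilde H'(s)$ commutes with the ground state projection of $\tilde H(s)$. The Riesz formula shows that this projection is constant, and hence equal to $|\Omega\rangle\langle\Omega|$.

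Each integral in \eqref{conj} therefore has $\Omega$ as an eigenvector. Subtracting the eigenvalues gives
\[
\tilde H(s)-E(s)=H+\sum_{x\in\Lambda}Y_x,\qquad Y_x=Y_x^*,\quad Y_x\Omega=0,\quad\|Y_x\|_{x,d+2}\le Cs,
\]
where $E(s)$ is the ground state energy and the last bound follows from \eqref{uniform}. By \eqref{formbound} and $H_0\le H/c$, there is a constant $\theta>0$, independent of $\Lambda$, such that
\[
\tilde H(s)-E(s)\ge(1-\theta s)H.
\]
Put $s_0=\min\{1,(1-\gamma'/\gamma)/\theta\}$. If $s_1\le s_0$, the gap on $[0,s_1]$ is in fact at least $\gamma'$. The perturbation is bounded for fixed $\Lambda$, so the spectrum varies continuously with $s$. The maximal such interval is therefore all of $[0,s_0]$. This proves (i).

The ground state in (i) is $\omega\circ\alpha_s^\Lambda$. Let $\Lambda\uparrow\bZ^d$. By Duhamel's formula and Lemma~\ref{lem:LR}, $\tau_t^s(\Psi_x)$ converges in norm, uniformly for $s$ and $t$ in compact sets. Hence each $D_x(s)$ converges, uniformly in $s$, and the limits form an almost local family. A second use of Duhamel's formula, with dominated convergence, shows that $\alpha_s^\Lambda(A)\to\alpha_s(A)$ for local $A$. Here $\alpha_s$ is the flow generated by the limiting interaction. The perturbed derivations also converge in norm on local observables. Thus \eqref{gapineq}, with gap $\gamma'$, passes to $\omega_s=\omega\circ\alpha_s$. This state is extendible by Proposition~\ref{prop:class}(ii).
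\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (i), put $\Psi_x=L(\Pi_{x,L}(h_x)-h_x)$. For each $n$, the norms $\|\Psi_x\|_{x,n}$ are bounded uniformly in $x$ and $L$. If $L$ is large, Theorem~\ref{thm:stable} applies with $\Phi=h$ and $s=1/L$. The perturbed interaction is $\Pi_{x,L}(h_x)$, which has finite range.

For (ii), let $H'$ be the GNS Hamiltonian of $h'$. Apply \eqref{LTQO} to $A^*A$ with $A=\Pi_{x,n/2}(a_x)$. This gives $\|a_xG_{x,n}\|\le\eps(n)$. The projections $G_{x,n}$ decrease with $n$. Setting $G_{x,0}=1$, we therefore have
\[
a_x=\sum_{n\ge1}a_xG_{x,n-1}(1-G_{x,n}).
\]
By \eqref{localgap}, $\sum_x\|(1-G_{x,n})\psi\|^2\le Cn^{p+d}\ip{\psi}{H'\psi}$ for local $\psi$. Consequently
\[
\ip{\psi}{H_0\psi}=\sum_x\|a_x\psi\|^2\le C\Big(\sum_{n\ge1}\eps(n)\,n^{(p+d)/2}\Big)^2\ip{\psi}{H'\psi}.
\]
Thus $H'\ge cH_0$ for some $c>0$, and Theorems~\ref{thm:gap} and~\ref{thm:stable} apply.
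\end{proof}

\end{document}
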